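\documentclass{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\newtheorem*{maintheorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\tA}{\widetilde{\mathrm{A}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\title[A finitely presented cyclic extension]{A Finitely Presented Cyclic Extension of a Group of Intermediate Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is not known whether a group of intermediate growth can be finitely presented. We show that adjoining a single automorphism is enough: there is a finitely generated, residually finite torsion group $N$ of intermediate growth with an automorphism $\varphi$ such that $N\rtimes_\varphi\ZZ$ is finitely presented. In particular, there is a finitely presented, residually finite group which is amenable but not elementary amenable.
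\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Grigorchuk's groups of intermediate growth \cite{Gri84} settled both Milnor's question on growth and Day's question on amenability, since a group of intermediate growth is amenable but not elementary amenable \cite{Cho80}. None of the known examples is finitely presented, and whether a finitely presented one exists is a basic open problem (see \cite{BGH13}).

One way to bring finite presentations into the subject is to pass to covers. For groups of intermediate growth this has given only negative results. Every finitely presented group which maps onto the first Grigorchuk group contains a non-abelian free subgroup \cite{GH01}, and the same holds for many of its relatives \cite{BGH13}. Benli and \"Ozdemir \cite{BO26} have recently obtained this conclusion for the simple amenable groups that come from minimal subshifts. They recall the open question whether any group of intermediate growth has a finitely presented amenable cover.

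Another way is to pass to overgroups. Grigorchuk \cite{Gri98} found a finitely presented ascending HNN extension of his first group, and other finitely presented amenable groups have been built in the same manner (for example in \cite{BV05}). In Grigorchuk's example the group of intermediate growth is properly contained in one of its conjugates, its normal closure is not finitely generated, and the extension is not residually finite \cite{SW02}. Very recently OpenAI announced an infinite finitely presented simple amenable group \cite{OAIa} and an infinite finitely presented torsion group \cite{OAIb}.

Here we ask whether a group of intermediate growth can be a \emph{normal} subgroup of a finitely presented amenable group. It can, and the quotient can be cyclic (Theorem \ref{mainthm}):

\begin{maintheorem*}
There is a finitely generated, residually finite torsion group $N$ of intermediate growth with an automorphism $\varphi$ such that $N\rtimes_\varphi\ZZ$ is finitely presented.
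\end{maintheorem*}

Thus all relations of $N$ follow from finitely many $\varphi$-orbits of relations. Replacing $\ZZ$ by a finite group in this statement would amount to finding a finitely presented group of intermediate growth. The theorem also solves Day's problem among finitely presented residually finite groups, where to our knowledge no example was available (Corollary \ref{cor:day}):

\begin{maintheorem*}
There is a finitely presented, residually finite group which is amenable but not elementary amenable.
\end{maintheorem*}

Our group $N\rtimes_\varphi\ZZ$ has exponential growth (Remark \ref{rem:exp}). So the two questions quoted above, on finitely presented groups of intermediate growth and on their amenable covers, remain open.

\vspace{0.2cm}
The proof uses presentations which we call \emph{circuits}. A circuit transforms a generating set into its image under $\varphi$ by a sequence of moves, each of which takes place inside a finite group. We define two operations on circuits, both of which replace $N$ by a wreath product. \emph{Unrolling} performs the moves in different direct factors. In any one factor, the generators which take no part in the move can then be kept far from all the others, and this is what makes the growth small. \emph{Compression} brings the number of moves back to an absolute constant. We find a circuit which is reproduced exactly by the two operations. This gives an isomorphism $N\cong N\wr_XQ$ with $Q$ finite, and this isomorphism contracts word length.

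Several ingredients are borrowed. Deducing subexponential growth and torsion from contraction is Grigorchuk's method \cite{Gri84}. Our contraction comes from the estimate of Bartholdi and Erschler on inverted orbits \cite{BE12}, by a count of traverses in the spirit of \cite{Nek18,BNZ22}. Groups isomorphic to their own wreath products, generated by perfect finite subgroups which occur as their own sections, go back to P.~M.~Neumann \cite{Neu86}. The idea of a finite set of rules that simulates itself is modelled on fixed-point tilings \cite{DRS12}.

\section{Preliminaries}

\subsection{Growth and wreath products}\mbox{}

\vspace{0.2cm}
Let $N$ be a group with a finite symmetric generating set. We write $|g|$ for word length and $\gamma(n)$ for the number of elements of length at most $n$. The growth of $N$ is \emph{subexponential} if $\lim\gamma(n)^{1/n}=1$, and \emph{intermediate} if in addition $\gamma$ is not bounded by a polynomial.

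Let a group $Q$ act on the left, not necessarily faithfully, on a finite set $X$. An element $g$ of $J\wr_XQ=J^X\rtimes Q$ is determined by its image in $Q$ and its \emph{sections} $g|_x\in J$, which satisfy $(gh)|_x=g|_{hx}\,h|_x$. By $J$ \emph{placed at} $x$ we mean the $x$-th factor of $J^X$. We will use the following standard presentation.

\begin{lemma}\label{lem:wreath}
Let $Q$ be $2$-transitive on $X$, let $x_0\in X$, and let $J$ be generated by subgroups $J_1,\ldots,J_k$. Let $\iota\colon Q\to\Gamma$ and $\theta\colon J\to\Gamma$ be homomorphisms such that each $\theta(J_a)$ commutes with the image of the stabilizer of $x_0$. Put $\theta_{qx_0}=\iota(q)\,\theta\,\iota(q)^{-1}$. Suppose that for all $a,b$ there are $x\ne x'$ such that $\theta_x(J_a)$ commutes with $\theta_{x'}(J_b)$. Then $\iota$ and the $\theta_x$ extend to a homomorphism $J\wr_XQ\to\Gamma$.
\end{lemma}

\begin{proof}
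The maps $\theta_x$ are well defined and are permuted by $Q$. By $2$-transitivity their images commute pairwise.
\end{proof}

Let $\mathsf a,\mathsf b,\mathsf c,\mathsf d$ be the standard generators of the first Grigorchuk group. They are involutions, and the group is transitive on every level $\{0,1\}^n$ of the binary tree. Let $\xi=111\ldots$ be the ray fixed by $\mathsf b,\mathsf c,\mathsf d$, and put
$$\Delta(R)=\max\ \bigl|\{\xi,\ s_1\xi,\ s_1s_2\xi,\ \ldots,\ s_1\cdots s_R\,\xi\}\bigr|,$$
where the maximum is over $s_1,\ldots,s_R\in\{1,\mathsf a,\mathsf b,\mathsf c,\mathsf d\}$.

\begin{theorem}[{\cite[Section 4]{BE12}}]\label{thm:BE}
There is $\alpha<1$ such that $\Delta(R)=O(R^\alpha)$.
\end{theorem}

\subsection{Superperfect groups}\mbox{}

\vspace{0.2cm}
A group $F$ is \emph{superperfect} if $H_1(F;\ZZ)=H_2(F;\ZZ)=0$. This class is closed under extensions, hence under finite direct products and the wreath products above. A homomorphism from a superperfect group lifts uniquely through every central extension of its target.

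We need two families of examples (see \cite{Kar87}). The first consists of the simple groups $\SL_n(\FF_2)$ with $n\ge5$. The second consists of the double covers $\tA(Y)$ of the alternating groups $\Alt(Y)$ with $|Y|\ge8$. In $\tA(Y)$ a product of two disjoint transpositions lifts to elements of order $4$. If $U\subseteq Y$ and $|U|\ge8$, then the preimage of $\Alt(U)$ is $\tA(U)$.

\begin{lemma}\label{lem:carmichael}
Fix distinct $o,o'\in Y$. Let $z$ be the central involution of $\tA(Y)$, and for $y\ne o,o'$ let $x_y$ be the lift of order $3$ of the cycle $(o\ o'\ y)$. These elements generate $\tA(Y)$, with defining relations
$$z^2=[z,x_y]=x_y^3=1,\qquad (x_yx_{y'})^2=z\quad(y\ne y').$$
\end{lemma}

\begin{proof}
The relations hold. Setting $z=1$ gives Carmichael's presentation of $\Alt(Y)$ \cite[Section 6.3]{CM80}, so they define a group of order at most $2|\Alt(Y)|$.
\end{proof}

Throughout, $P=\SL_5(\FF_2)$. A \emph{mark} of a group $J$ is a homomorphism $P\to J$. Marks are said to generate $J$, or to commute, if their images do.

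\begin{lemma}\label{lem:split}
Let $F$ be a superperfect group generated by marks $f_1,\ldots,f_k$. Let $u_1,\ldots,u_k$ and $u_1',\ldots,u_k'$ be marks of a group $\Gamma$ such that every $u_a$ commutes with every $u_b'$. If some homomorphism $F\to\Gamma$ takes each $f_a$ to $u_au_a'$, then some homomorphism $F\to\Gamma$ takes each $f_a$ to $u_a$.
\end{lemma}

\begin{proof}
Let $E$ and $E'$ be generated by the $u_a$ and the $u_a'$ respectively. Then $E\cap E'$ is central in $E$, so the homomorphism $F\to EE'/E'\cong E/(E\cap E')$ lifts to $E$. The lift takes $f_a$ to $u_a$, by uniqueness of lifts for $P$.
\end{proof}

For a finite set $Z$, let $V(Z)$ be the set of non-zero vectors in the $\FF_2$-space with basis $Z$, and let $\SL(Z)$ be the special linear group of this space. It is $2$-transitive on $V(Z)$. We abbreviate
$$J\wr Z=J\wr_{V(Z)}\SL(Z).$$
If $Z'\subseteq Z$ then $J\wr Z'\le J\wr Z$, and the subgroups belonging to disjoint subsets generate their direct product. For distinct $a,b\in Z$, the elementary matrix $e_{ab}$ sends $b$ to $b+a$ and fixes the other basis vectors.

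\begin{lemma}\label{lem:four}
Let $Z_1,\ldots,Z_k$ be sets whose sizes are distinct positive multiples of $10$. Then $\prod_jP\wr Z_j$ is generated by four marks, each with non-trivial image in $\prod_j\SL(Z_j)$. In particular, the latter group is generated by four non-trivial marks.
\end{lemma}

\begin{proof}
First take one factor, with $Z=\{1,\ldots,5n\}$. Let $\mu_1$ act diagonally on the blocks $\{5q+1,\ldots,5q+5\}$ with $0\le q<n$, and let $\mu_2$ act diagonally on the blocks $\{5q+3,\ldots,5q+7\}$ with $0\le q<n-1$. Let $\mu_3$ act on $\{1,\ldots,5\}$ only. Let $\mu_4(p)$ be the product of $\mu_3(p)$ with $p$ placed at the basis vector $6$.

Let $E$ be generated by these marks. If $E$ contains some $e_{ab}$ with $a,b$ in one block, then conjugation by $\mu_1$ or $\mu_2$ shows that $E$ contains the special linear group of that block. Consecutive blocks share at least two indices. Starting from $\mu_3$ we therefore obtain all $e_{a,a+1}$ and $e_{a+1,a}$. So $E$ contains $\SL(Z)$, and $\mu_4$ gives $E=P\wr Z$.

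For several factors take these marks in all factors at once. They generate a subdirect product. The only simple quotient of $P\wr Z_j$ is $\SL(Z_j)$, and these groups are pairwise non-isomorphic. By Goursat's lemma and induction, the subdirect product is the whole product.
\end{proof}

\subsection{Circuits}\mbox{}

\begin{definition}
A circuit $\cC$ consists of the following data.
\begin{enumerate}
\item Finite sets $I_0,\ldots,I_T$ of wires, and a bijection $i\mapsto i^+$ from the initial wires $I_0$ to the final wires $I_T$. Each wire belongs to $I_t$ for an interval of values of $t$, and some $I_t$ is disjoint from $I_0\cup I_T$.
\item For $1\le t\le T$, a non-trivial finite superperfect group $J_t$, called a gate. It has one mark for each of its inputs $i\in I_{t-1}\setminus I_t$ and each of its outputs $i\in I_t\setminus I_{t-1}$. The input marks generate $J_t$, and so do the output marks.
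\end{enumerate}
The data in (1) form the shape of $\cC$.
\end{definition}

Every wire is an input or an output of some gate. The group $G(\cC)$ is generated by a stable letter $\varphi$ and a copy $P_i=\{p_i\mid p\in P\}$ of $P$ for each wire $i$. Its relations are all those which hold among the marks in each gate, together with
$$\varphi\,p_i\,\varphi^{-1}=p_{i^+}\qquad(i\in I_0,\ p\in P).$$
Thus each wire is a mark of $G(\cC)$, and each gate maps to $G(\cC)$. Let $N(\cC)$ be the subgroup generated by the wires.

\begin{lemma}\label{lem:circuit}
The group $G(\cC)$ is finitely presented. For every $t$ the wires in $I_t$ generate $N(\cC)$, and $G(\cC)=N(\cC)\rtimes\langle\varphi\rangle$ with $\langle\varphi\rangle\cong\ZZ$.
\end{lemma}

\begin{proof}
The first claim holds because the gates are finite. The sets $I_{t-1}$ and $I_t$ generate the same subgroup, which gives the second claim. Applying it to $I_0$ and $I_T$ shows that $\varphi$ normalizes $N(\cC)$. The quotient is $\ZZ$.
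\end{proof}

We also write $\varphi$ for the resulting automorphism of $N(\cC)$. An \emph{identity gate} is the group $P$ with one input and one output, both marked by the identity map. A circuit has \emph{six layers} if there are $0=t_0<\cdots<t_6=T$ such that the sets $I^\ell=I_{t_\ell}$ partition the wires. The inputs of the gates in the $\ell$-th layer then partition $I^{\ell-1}$, and their outputs partition $I^\ell$.

\section{Main results and proofs}

\subsection{Unrolling a circuit}\label{sec:unroll}\mbox{}

\vspace{0.2cm}
Let $\cC$ be a circuit and put $N=N(\cC)$. Suppose that we are given some disjoint pairs of gates, called \emph{twins}. Twins are copies of the same group, with bijections between their inputs and between their outputs which match the marks. Fix an integer $R\ge5$. We construct a circuit $\cU(\cC)$ with six layers.

\vspace{0.2cm}
\noindent\textbf{The set $Y$.}
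Choose a level $\Omega=\{0,1\}^n$ whose Schreier graph for $\mathsf a,\mathsf b,\mathsf c,\mathsf d$ has a vertex $\omega_0$ at distance $R$ from $1^n$. Let $\Lambda$ be the set of $31$ non-zero vectors on which $P$ acts, and fix $\lambda_0\in\Lambda$. An \emph{arm} is a copy of $\Omega\times\Lambda$. Its \emph{tip} is the point $(1^n,\lambda_0)$ and its \emph{root} is the subset $\{\omega_0\}\times\Lambda$.

Give each wire $i$ of $\cC$ its own arm $Y_i$, with tip $y_i$ and root $\rho_i$, except that $i$ and $i^+$ share an arm for $i\in I_0$. Distinct wires in $I_{t-1}\cup I_t$ then have distinct arms. Let $Y$ be the disjoint union of the arms and two further points $o,o'$. Put
$$Y_i^\circ=Y_i\cup\{o,o'\},\qquad H=\{o,o'\}\cup\bigcup_i\rho_i,\qquad W_i=P\wr_{Y_i^\circ}\tA(Y_i^\circ).$$

Each arm $Y_i$ has two kinds of \emph{rooted marks} in $\tA(Y)$.
\begin{itemize}
\item Five \emph{arm marks}. For $s\in\{1,\mathsf a,\mathsf b,\mathsf c,\mathsf d\}$, let $\hat s$ act as $s$ on $\Omega\times\{\lambda_0\}$ and trivially on the rest of $Y_i$. Take the lift of the action $p\mapsto\hat s\,(1\times p)\,\hat s$ of $P$ on $Y_i$.
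\item The \emph{hub marks}. These are non-trivial marks generating $\tA(\{o,o'\}\cup\rho_i)$. They exist because $\Alt(33)$ is simple and contains $P$, and we choose them once and for all.
\end{itemize}
An element of an arm mark acts on $Y_i$ in the form
\begin{equation}\label{eq:arm}
(\omega,\lambda)\longmapsto(s_\lambda\omega,\ p\lambda),\qquad s_\lambda\in\{1,\mathsf a,\mathsf b,\mathsf c,\mathsf d\}.
\end{equation}
The arm marks generate a transitive group on $Y_i$. By Lemma \ref{lem:carmichael}, the rooted marks of $Y_i$ therefore generate $\tA(Y_i^\circ)$. Marks of $\tA(Y)$ with disjoint supports commute, since $P$ is perfect.

\vspace{0.2cm}
\noindent\textbf{The wires.}
Put $L=N\wr_Y\tA(Y)$, and let $\varphi$ act on $L$ through the sections. We call the factors of $L^T$ \emph{rows}, and let $\ZZ$ act on $L^T$ by
\begin{equation}\label{eq:shift}
(g_1,\ldots,g_T)\longmapsto(g_2,\ldots,g_T,\varphi(g_1)).
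\end{equation}
Each wire of $\cU(\cC)$ will have a \emph{value}, which is a mark of $L^T$.

The initial wires of row $t$ are one \emph{rooted wire} for each rooted mark, and one \emph{lamp wire} for each $i\in I_{t-1}$. Their values lie in row $t$, and are the rooted mark itself and $P_i$ placed at $y_i$. The final wires of row $t$ are defined in the same way with $I_t$ in place of $I_{t-1}$. The bijection $+$ takes the initial wires of row $t\ge2$ to the corresponding final wires of row $t-1$. It takes those of row $1$ to those of row $T$, using $i\mapsto i^+$ on lamp wires. This agrees with \eqref{eq:shift}.

\vspace{0.2cm}
\noindent\textbf{The gates.}
A wire which is not mentioned in a layer passes through an identity gate.

\emph{Layers 1--3} perform the following \emph{checks} on the initial wires:
\begin{itemize}
\item a gate $P\times P$ for each pair of wires in different rows;
\item a gate $P\times P$ for each pair of wires in the same row which belong to different arms and are not both hub marks;
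\item in each row, a gate $\tA(H)$ for all hub marks together.
\end{itemize}
In layer 1 each wire is copied once for every check in which it occurs, by a gate $P$ with one input and several outputs, all marked by the identity. Layer 2 consists of the checks, whose output marks equal their input marks. Layer 3 is the reverse of layer 1.

\emph{Layer 4} contains a gate $W_i$ in row $t$ for each input $i$ of $J_t$. Its inputs are the rooted marks of $Y_i$ and $P$ placed at $y_i$. Its outputs are the same rooted marks and $P$ placed at $o$.

\emph{Layer 5} applies the gate $J_t$ to these wires placed at $o$ in row $t$.

\emph{Layer 6} contains a gate $W_i$ in row $t$ for each output $i$ of $J_t$. It moves $P$ from $o$ to $y_i$, in the reverse manner to layer 4.

\vspace{0.2cm}
For twins $J_t,J_{t'}$ we modify the last three layers. If $i,i'$ are corresponding wires of the twins, we replace the gates $W_i$ and $W_{i'}$ by the single gate $W_i\times W_{i'}$. Its two marks placed at $o$ are replaced by one diagonal mark $\delta$. In layer 5 we apply just one copy of $J_t$ to these diagonal marks, and call it a \emph{special} gate. It maps to $L^T$ by placing $J_t$ at $o$ in row $t$ and $J_{t'}$ at $o$ in row $t'$.

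The rooted marks and $\delta$ do generate $W_i\times W_{i'}$. Indeed, if $h\in\tA(Y_{i'}^\circ)$ moves $o$, then $[\delta(p),h\delta(q)h^{-1}]$ is $[p,q]$ placed at $o$ in $W_i$. So $\cU(\cC)$ is a circuit. We record what it depends on.

\begin{enumerate}
\item[(U)] The shape of $\cU(\cC)$ depends only on the shape of $\cC$ and the pairing of twins, and not on $R$. The non-special gates with their marks depend only on these data, on $R$, and on the gates of $\cC$ which have no twin.
\end{enumerate}

\begin{theorem}\label{thm:unroll}
The values define an isomorphism $G(\cU(\cC))\to L^T\rtimes\ZZ$, which takes $N(\cU(\cC))$ onto $L^T$.
\end{theorem}

\begin{proof}
Write $\Gamma=G(\cU(\cC))$ and let $\tau$ be its stable letter. The values satisfy the relations of $\Gamma$, and they generate $L^T$ by Lemma \ref{lem:circuit}. It is therefore enough to construct a homomorphism $L^T\rtimes\ZZ\to\Gamma$ which takes the value of each initial wire to that wire and the generator of $\ZZ$ to $\tau$.

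Let $E_t\le\Gamma$ be generated by the initial wires of row $t$. By the checks, these subgroups commute pairwise.

\emph{Step 1: the rooted groups.} No gate changes a rooted wire, so $\tau$ conjugates the rooted wires of row $t$ to those of row $t-1$, with indices modulo $T$. Every arm $Y_i$ occurs in a gate $W_i$ in some row. Hence its rooted wires satisfy the relations of $\tA(Y_i^\circ)$ in every row.

Fix a row. We obtain elements $x_y\in\Gamma$ for all $y\ne o,o'$, and an element $z$ for each arm. The check $\tA(H)$ shows that $z$ is the same for all arms, and that $(x_yx_{y'})^2=z$ when $y,y'$ lie in the roots of different arms. The arm marks of one arm are transitive on it and commute with the rooted marks of the other arm. Conjugating by them gives the same relation for all $y,y'$ in different arms. By Lemma \ref{lem:carmichael} we get homomorphisms $\iota_t\colon\tA(Y)\to E_t$ with $\tau\iota_t\tau^{-1}=\iota_{t-1}$.

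\emph{Step 2: the gates of $\cC$.} For each arm choose $h_i\in\tA(Y_i^\circ)$ taking $y_i$ to $o$. For $i\in I_{t-1}\cup I_t$, let $l_{t,i}$ be the initial or final lamp wire of row $t$ which belongs to $i$. When both exist they are equal in $\Gamma$. Put
$$m_{t,i}=\iota_t(h_i)\,l_{t,i}\,\iota_t(h_i)^{-1}.$$
If $i$ is an input or output of $J_t$, then $m_{t,i}$ is the image of the mark placed at $o$ in $W_i$. We claim that these marks satisfy the relations of $J_t$.

If $J_t$ has no twin, this is imposed in layer 5. Suppose that it has a twin $J_{t'}$. Since gates are generated by their inputs, the special gate and all the associated gates $W_i\times W_{i'}$ map into $E_tE_{t'}$. The subgroup $E_t$ is normal in $E_tE_{t'}$, and $W_i$ is normally generated by $\tA(Y_i^\circ)$. Hence $W_i$ maps into $E_t$, and likewise $W_{i'}$ maps into $E_{t'}$. So the marks $m_{t,i}$ in question commute with all the $m_{t',i'}$. The products $m_{t,i}m_{t',i'}$ satisfy the relations of the special gate, and Lemma \ref{lem:split} proves the claim.

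By the definition of $+$, the mark $m_i=\tau^{t-1}m_{t,i}\tau^{1-t}$ does not depend on $t$, and $\tau^Tm_i\tau^{-T}=m_{i^+}$ for $i\in I_0$. So there is a homomorphism $\theta\colon G(\cC)\to\Gamma$ which takes each wire $i$ to $m_i$ and $\varphi$ to $\tau^T$.

\emph{Step 3: the first row.} Let $i\in I_0$. It is an input of some gate $J_t$. Conjugating by $\tau^{t-1}$, we see that $l_{1,i}$ and $\iota_1(\tA(Y_i^\circ))$ satisfy the relations of $W_i$. By the checks, $l_{1,i}$ also commutes with the initial wires of row $1$ on the other arms. Thus $l_{1,i}$ commutes with $z$ and with all $x_y$ for $y\ne y_i$, hence with the stabilizer of $y_i$.

Now apply Lemma \ref{lem:wreath} to the generating subgroups $P_i$, $i\in I_0$, of $N$. Its last hypothesis comes from the checks for two different wires, and from $W_i$ for one wire. We obtain a surjection $\eta\colon L\to E_1$ extending $\iota_1$ and $\theta|_N$. It satisfies $\tau^T\eta\,\tau^{-T}=\eta\circ\varphi$.

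\emph{Step 4: all rows.} Put $\eta_t=\tau^{1-t}\eta\,\tau^{t-1}$. This map takes the values of the initial wires of row $t$ to these wires. As these values generate $L$, its image is $E_t$. So the $\eta_t$ combine to a homomorphism $L^T\to\Gamma$. Finally $\tau\eta_t\tau^{-1}=\eta_{t-1}$ for $t\ge2$ and $\tau\eta_1\tau^{-1}=\eta_T\circ\varphi$, in agreement with \eqref{eq:shift}.
\end{proof}

\subsection{Compressing a circuit}\label{sec:compress}\mbox{}

\vspace{0.2cm}
Let $\cD$ be a circuit with six layers and wire sets $I^0,\ldots,I^6$. Suppose that some, but not all, gates of the fifth layer are declared \emph{special}. Their inputs and outputs are the \emph{special wires}. We construct a circuit $\cK(\cD)$.

Number the wires of $\cD$ by $1,2,\ldots$, starting with the special wires and giving $i$ and $i^+$ the same number. To the wire $i$ with number $k$ assign a set $Z_i$ of size $5\cdot2^k$, with disjoint sets for different numbers. Let $Z$ be the union of all these sets and $Z_*$ the union over the special wires. For a gate $J$, let $Z_J$ be the union over its inputs and outputs. Within one layer the sets $Z_J$ are disjoint and have distinct sizes. Fix $v_*\in Z_*$.

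A \emph{cable} is a group together with four generating marks given by Lemma \ref{lem:four}. It stands for four wires. We use the following cables.
\begin{itemize}
\item $C_\ell=\prod P\wr Z_i$, over the non-special wires $i\in I^\ell$, for $0\le\ell\le6$. The cables $C_0$ and $C_6$ are the same group with the same marks.
\item $P\wr Z_i$ for each special wire $i$, and the products $M^-$ and $M^+$ of these groups over the special wires in $I^4$ and in $I^5$ respectively.
\item Nine \emph{linear} cables: $A=\SL(Z)$, $A_*=\SL(Z_*)$, $A_0=\SL(Z\setminus\bigcup_{i\in I^0}Z_i)$, and $A_\ell=\prod\SL(Z_J)$ for $1\le\ell\le6$, over the non-special gates $J$ of layer $\ell$.
\end{itemize}
For each special wire $i$ we also use a single wire $[i]$. Put
$$D_\ell=\prod J\wr Z_J,$$
again over the non-special gates of layer $\ell$. The gates of $\cK(\cD)$ are as follows, in this order.

\begin{center}
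\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|l|l}
gate & inputs & outputs\\ \hline
$A$ & all linear cables & all linear cables\\
$C_0\times A_0$ & $C_0,\ A_0$ & $C_0,\ A_0$\\
$D_\ell$ for $\ell=1,2,3$ & $C_{\ell-1},\ A_\ell$ & $C_\ell,\ A_\ell$\\
$D_4$ & $C_3,\ A_4$ & $C_4,\ M^-,\ A_4$\\
$D_5$ & $C_4,\ A_5$ & $C_5,\ A_5$\\
$M^-$ & $M^-$ & its factors $P\wr Z_i$\\
$P\wr Z_*$ for each special $i\in I^4$ & $P\wr Z_i,\ A_*$ & $[i],\ A_*$\\
each special gate of $\cD$ & $[i]$ for its inputs $i$ & $[i]$ for its outputs $i$\\
$P\wr Z_*$ for each special $i\in I^5$ & $[i],\ A_*$ & $P\wr Z_i,\ A_*$\\
$M^+$ & its factors $P\wr Z_i$ & $M^+$\\
$D_6$ & $C_5,\ M^+,\ A_6$ & $C_6,\ A_6$
\end{tabular}
\end{center}

At the end every wire passes through an identity gate. The initial wires are those of $C_0$ and of the linear cables. The bijection $+$ takes $C_0$ to $C_6$ and each linear cable to itself.

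A factor $P\wr Z_i$ of a cable maps to $J\wr Z_J$ by the mark of $i$ in $J$ and the inclusion $Z_i\subseteq Z_J$. All other maps from cables to gates are inclusions. The mark of $[i]$ in $P\wr Z_*$ is $P$ placed at $v_*$. Every gate is superperfect, and it is generated by its inputs and by its outputs, because $\SL(Z')$ is transitive on $V(Z')$ for every set $Z'$. So $\cK(\cD)$ is a circuit.

We call the eight gates $A,\ C_0\times A_0,\ D_1,\ldots,D_6$ \emph{big}. The gates which are neither big nor special are \emph{small}. The following facts can be read off the table.

\begin{enumerate}
\item[(K1)] The numbers of inputs and outputs of the big gates do not depend on $\cD$.
\item[(K2)] The shape of $\cK(\cD)$, and its small gates with their marks, depend only on the numbers of inputs and outputs of the special gates of $\cD$.
\item[(K3)] The set $Z$ depends only on the shape of $\cD$ and on which gates are special. The big gates with their marks depend only on these data and on the non-special gates of $\cD$.
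\end{enumerate}

Each cable and gate maps to $N(\cD)\wr Z$. The factor $P\wr Z_i$ and the gate $P\wr Z_*$ which belong to a wire $i$ are mapped using $P\to P_i$. The factor $J\wr Z_J$ is mapped using $J\to N(\cD)$. The special gates are placed at $v_*$. Let $\ZZ$ act on $N(\cD)\wr Z$ by applying the stable letter of $\cD$ to all sections.

\begin{theorem}\label{thm:compress}
These maps define an isomorphism $G(\cK(\cD))\to(N(\cD)\wr Z)\rtimes\ZZ$, which takes $N(\cK(\cD))$ onto $N(\cD)\wr Z$.
\end{theorem}

\begin{proof}
Write $\Gamma=G(\cK(\cD))$ and let $\tau$ be its stable letter. The maps define a surjective homomorphism. As before, we construct a homomorphism in the other direction which inverts it on $\tau$ and on the initial wires.

No gate changes a linear cable. So the first gate gives a homomorphism $A\to\Gamma$ which restricts to all linear cables and commutes with $\tau$. For each wire $i$ of $\cD$ the cables give a homomorphism $P\wr Z_i\to\Gamma$. It agrees with $A\to\Gamma$ on $\SL(Z_i)$, because $\SL(Z_i)$ lies in $A_\ell$ inside some $D_\ell$. For $v\in V(Z_i)$ let $l_{i,v}$ be the image of $P$ placed at $v$.

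Call the wire $i$ \emph{good} if $l_{i,v}$ commutes with the stabilizer of $v$ in $A$, for one and hence for every $v\in V(Z_i)$. In that case conjugation by $A$ defines $l_{i,v}$ for all $v\in V(Z)$.

\emph{The wires in $I^0$ are good.} Let $i\in I^0$ and let $v\in Z_i$ be a basis vector. Its stabilizer is generated by the $e_{ab}$ with $b\ne v$. By the gates $D_1$ and $C_0\times A_0$, the mark $l_{i,v}$ commutes with those of them which lie in $A_1$ or $A_0$. Every gate $J$ of the first layer has an output, so $Z_J$ shares at least ten indices with the set defining $A_0$. Using these as intermediate indices in the identity $[e_{ab},e_{bc}]=e_{ac}$, we obtain all the generators of the stabilizer.

\emph{All wires are good, and for each $v$ the marks $l_{i,v}$ satisfy the relations of the gates of $\cD$.} We go through the layers in order. Let $J$ be a gate whose inputs are good.

If $J$ is not special, we have a homomorphism $J\wr Z_J\to\Gamma$. For $v\in V(Z_J)$, it takes the input marks of $J$ placed at $v$ to the $l_{i,v}$. As these marks generate $J$, the image of this copy of $J$ commutes with the stabilizer of $v$. So the outputs are good, and the relations of $J$ hold at $v$.

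If $J$ is special, the gates $P\wr Z_*$ show that $[i]=l_{i,v_*}$ for each input $i$. The output wires $[i]$ lie in the subgroup generated by these, so they commute with the stabilizer of $v_*$. The subsequent gates $P\wr Z_*$ then show that each output $i$ is good, with $l_{i,v_*}=[i]$. So the relations of $J$ hold at $v_*$. In both cases they hold at every vector, by conjugation.

Since $\tau l_{i,v}\tau^{-1}=l_{i^+,v}$ for $i\in I^0$, each $v$ gives a homomorphism $G(\cD)\to\Gamma$ which takes the wire $i$ to $l_{i,v}$ and the stable letter to $\tau$. The wires in $I^0$ generate $N(\cD)$, and the cable $C_0$ supplies the last hypothesis of Lemma \ref{lem:wreath} for them. We obtain a homomorphism $N(\cD)\wr Z\to\Gamma$ which is compatible with $\tau$, as required.
\end{proof}

\subsection{A circuit which reproduces itself}\mbox{}

\begin{theorem}\label{thm:fixed}
There are circuits $\cC,\cD$ and an integer $R\ge5$ with
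$$\cD=\cU(\cC)\qquad\text{and}\qquad\cC=\cK(\cD).$$
The twins in $\cC$ pair its eight big gates with its special gates. Moreover, if $T$ is the number of gates of $\cC$, then
\begin{equation}\label{eq:R}
124\,T\,|V(Z)|\,\frac{\Delta(R)}{R}\le\frac12 .
\end{equation}
\end{theorem}

\begin{proof}
We make the choices in the following order.
\begin{enumerate}
\item Declare that $\cD$ will have eight special gates, whose numbers of inputs and outputs are those of the eight big gates. These numbers are known by (K1).
\item By (K2) this fixes the shape of $\cC$, hence $T$, and the small gates of $\cC$. Declare the $j$-th big gate and the $j$-th special gate of $\cC$ to be twins.
\item By (U) this fixes the shape of $\cD$, and its special gates have the numbers of inputs and outputs declared in (1). By (K3) the set $Z$ is now fixed.
\item Choose $R\ge5$ satisfying \eqref{eq:R}, using Theorem \ref{thm:BE}.
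\item The gates of $\cC$ without a twin are the small ones. So by (U) the non-special gates of $\cD$ are now fixed, and by (K3) so are the big gates of $\cC$.
\item In both circuits, let the $j$-th special gate be a copy of the $j$-th big gate with its marks.
\end{enumerate}
All data of $\cC$ and $\cD$ are now defined, and both equalities hold by construction.
\end{proof}

From now on we fix these circuits and put $N=N(\cC)$. Theorems \ref{thm:compress} and \ref{thm:unroll} give an isomorphism
\begin{equation}\label{eq:psi}
N\ \cong\ \bigl(N\wr_Y\tA(Y)\bigr)^T\wr Z\ =\ N\wr_XQ,
\end{equation}
where $X=V(Z)\times\{1,\ldots,T\}\times Y$ and $Q=\tA(Y)^T\wr Z$ is finite. In particular $N$ is infinite.

\subsection{Growth, torsion and residual finiteness}\mbox{}

\vspace{0.2cm}
Let $S\subseteq N$ be the union of the images of the gates of $\cC$. It is a finite symmetric generating set, and we measure length with respect to it. We first describe the sections of a word under \eqref{eq:psi}.

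Fix a row $t$. Call the wires in $I_{t-1}\cap I_t$ \emph{idle}. Let $U_t$ be the union of the sets $Y_i^\circ$ over the inputs and outputs of $J_t$. It is disjoint from the arms of the idle wires. The following elements of $L$ are called \emph{elementary} for row $t$:
\begin{enumerate}
\item[(a)] the images of the elements of $J_t\wr_{U_t}\tA(U_t)$;
\item[(b)] the elements of $\tA(H)$;
\item[(c)] the elements of the arm marks;
\item[(d)] the elements of $P_i$ placed at $y_i$, for idle $i$.
\end{enumerate}
By Section \ref{sec:compress}, the section of any $s\in S$ at $v\in V(Z)$ lies in the image of a gate of $\cD$. By Section \ref{sec:unroll}, its component in row $t$ is a product of two elementary elements. Fix such an expression for all $s,v,t$.

Let $w$ be a word of length $n$ in $S$ and let $x=(v,t,y)\in X$. The component in row $t$ of $w|_v$ is now written as a word $e_{2n}\cdots e_1$ in elementary elements. Follow the trajectory $y,\ e_1y,\ e_2e_1y,\ldots$ in $Y$. When a letter of type (a) is applied to a point of $U_t$, record its section there, with \emph{colour} $0$. When a letter of type (d) for the wire $i$ is applied to $y_i$, record its section with colour $i$.

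All other sections along the trajectory are trivial, so $w|_x$ is the product of the recorded elements. Recorded elements of one colour lie in one finite subgroup contained in $S$. A \emph{change} is a pair of consecutive recorded elements with different colours. If $\nu(w,x)$ is the number of changes, then
\begin{equation}\label{eq:nu}
\bigl|\,w|_x\bigr|\le\nu(w,x)+1.
\end{equation}

\begin{lemma}\label{lem:changes}
There is a constant $C$ such that for every word $w$ of length $n$,
$$\max_{x\in X}\nu(w,x)\le\frac{2n}{R}\qquad\text{and}\qquad\sum_{x\in X}\nu(w,x)\le\frac n2+C.$$
\end{lemma}

\begin{proof}
Fix $v$ and $t$. During a change, the trajectory travels between the tip $y_i$ of an idle wire and the complement of $Y_i$. The points of $Y_i\setminus\rho_i$ are moved only by the arm marks of $Y_i$. By \eqref{eq:arm}, these move the $\Omega$-coordinate along at most one edge. So the trajectory travels between $y_i$ and $\rho_i$, and this takes at least $R$ letters. This proves the first inequality.

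Call a change a \emph{departure from $i$} if its first colour is the idle wire $i$. Of any two consecutive changes at least one is a departure. So $\nu(w,x)$ is at most one more than twice the number of departures.

We count the departures from $i$, over all starting points $y\in Y$ together. Let $h_1,\ldots,h_k$ be the letters which belong to the arm marks of $Y_i$, in the order in which they are applied. Within a departure, consider the first arrival in $\rho_i$ and the last exit from $y_i$ before it. Let $h_{u+1}$ be the letter which causes this exit. The index $u$ determines both the starting point $y$ and the departure. Moreover
$$h_{u+j}\cdots h_{u+1}\,y_i\ne y_i\qquad(1\le j\le R).$$
It follows that in a window $u_0\le u<u_0+R$, the indices of departures give distinct points
$$(h_u\cdots h_{u_0+1})^{-1}y_i.$$
Let $(\omega,\lambda)$ be such a point. By \eqref{eq:arm} we have $\omega=s_1\cdots s_j(1\cdots1)$ for some $j<R$, where the sequence $s_1,s_2,\ldots$ in $\{1,\mathsf a,\mathsf b,\mathsf c,\mathsf d\}$ depends only on $\lambda$ and the window. So for each of the $31$ values of $\lambda$ there are at most $\Delta(R)$ values of $\omega$. Hence there are at most $31\Delta(R)(k/R+1)$ departures from $i$.

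The numbers $k$ for the different idle wires add up to at most $2n$. Therefore
$$\sum_{y\in Y}\nu\bigl(w,(v,t,y)\bigr)\le124\,\frac{\Delta(R)}R\,n+C',$$
with $C'$ independent of $w$. Now sum over $v$ and $t$ and use \eqref{eq:R}.
\end{proof}

\begin{lemma}\label{lem:growth}
The group $N$ is a torsion group of intermediate growth.
\end{lemma}

\begin{proof}
Put $d=|X|$ and $\kappa=\lim\gamma(n)^{1/n}$. An element of length at most $n$ is determined by its image in $Q$ and by $d$ sections. By \eqref{eq:nu} and Lemma \ref{lem:changes}, these have total length at most $n/2+C+d$. Given $\kappa'>\kappa$, choose $c$ with $\gamma(k)\le c\,(\kappa')^k$ for all $k$. Then
$$\gamma(n)\le|Q|\,(n/2+C+d+1)^d\,c^d\,(\kappa')^{n/2+C+d}.$$
Hence $\kappa\le\sqrt{\kappa'}$ for all $\kappa'>\kappa$, and so $\kappa=1$.

We prove by induction on $n=|g|$ that every $g\in N$ has finite order. Let $w$ be a word of length $n\ge1$ for $g$, and let $x\in X$ lie in a cycle of length $k$ of $g$. Read the sequence recorded by $x$ along $w^k$ cyclically, and let $\nu$ be its number of changes. If $\nu=0$, then $g^k|_x$ lies in a finite group. Otherwise $g^k|_x$ is conjugate to an element of length at most $\nu$.

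Along $w^{km}$, each of the $k$ points of the cycle records at least $m\nu-1$ changes. Lemma \ref{lem:changes} gives $k(m\nu-1)\le kmn/2+C$ for all $m$, so $\nu\le n/2$. By induction $g^k|_x$ has finite order. Now $g^{|Q|}$ lies in $N^X$ and its coordinates are powers of these elements. So $g$ has finite order.

A finitely generated torsion group of polynomial growth is virtually nilpotent \cite{Gro81}, hence finite. As $N$ is infinite, its growth is intermediate.
\end{proof}

\begin{lemma}\label{lem:rf}
The group $N$ is residually finite.
\end{lemma}

\begin{proof}
Using \eqref{eq:psi}, put $K_0=N$ and $K_{j+1}=K_j^X$. These are normal subgroups of finite index, and their intersection $K$ satisfies $K=K^X$. We show that $K$ is trivial.

Put $\bar N=N/K$ and $\bar L=\bar N\wr_Y\tA(Y)$, so that $\bar N\cong\bar L^T\wr Z$. Call a wire or gate of $\cC$ \emph{faithful} if it maps injectively to $\bar N$, and likewise for $\cD$ and $\bar L^T$. Since $P$ is simple, a wire is faithful as soon as its image is non-trivial. We check in turn that everything is faithful.
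\begin{enumerate}
\item The wires of $\cC$. Those which belong to cables have non-trivial image in $\SL(Z)$, by Lemma \ref{lem:four}. A wire $[i]$ belongs to a special gate, and the corresponding wire of the big twin occurs as one of its sections.
\item The wires of $\cD$. Their values are non-trivial rooted marks, or have wires of $\cC$ as sections.
\item The small gates of $\cC$. Each is $P$, or a product of groups $P\wr Z'$ over disjoint sets $Z'$, in which each $P$ is a wire of $\cD$.
\item The non-special gates of $\cD$. Each is one of $P$, $\tA(H)$, $W_i$, a product $W_i\times W_{i'}$ over two rows, a small gate of $\cC$ placed at $o$, or $P\times P$. In the last case we use that two commuting non-abelian simple subgroups generate their direct product.
\item The big gates of $\cC$. Each is a product, over disjoint sets $Z'$, of groups $J\wr Z'$, where $J$ is trivial, a wire of $\cD$ or a non-special gate of $\cD$.
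\item The special gates of $\cC$. Each fixes $X$ pointwise and has its big twin as a section.
\end{enumerate}
Thus $K\cap S=\{1\}$. Suppose that $g\in K$ is a non-trivial element of minimal length $n$, so that $n\ge2$. Its sections lie in $K$. By \eqref{eq:nu} and Lemma \ref{lem:changes} they have length at most $1+2n/5<n$, so they are trivial. Hence $g=1$, a contradiction.
\end{proof}

The results stated in the introduction now follow.

\begin{theorem}\label{mainthm}
There is a finitely generated, residually finite torsion group $N$ of intermediate growth with an automorphism $\varphi$ such that $N\rtimes_\varphi\ZZ$ is finitely presented.
\end{theorem}

\begin{proof}
Take $N=N(\cC)$ with $\cC$ as in Theorem \ref{thm:fixed}, and apply Lemmas \ref{lem:circuit}, \ref{lem:growth} and \ref{lem:rf}.
\end{proof}

\begin{corollary}\label{cor:day}
The finitely presented group $G=N\rtimes_\varphi\ZZ$ is residually finite and amenable, but not elementary amenable.
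\end{corollary}

\begin{proof}
Since $N$ is finitely generated and residually finite, its characteristic subgroups of finite index intersect trivially. The corresponding quotients of $G$ are virtually cyclic, so $G$ is residually finite. Groups of subexponential growth are amenable, and amenability is preserved by extensions. Finally, a finitely generated elementary amenable group cannot have intermediate growth \cite{Cho80}. So neither $N$ nor $G$ is elementary amenable.
\end{proof}

\begin{remark}\label{rem:exp}
The group $G$ has exponential growth. To see this, let $\Psi\colon N^T\to N$ place the $t$-th coordinate at $(v_*,t,o)$. Then $\varphi$ acts on the image of $\Psi$ by \eqref{eq:shift}. Let $a$ be an involution in the gate $A$ which fixes $v_*$. It is fixed by $\varphi$ and commutes with the image of $\Psi$. Let $b$ be the corresponding element of the twin of $A$, and put $b_k=\varphi^k(b)$.

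Then $b$ is the image under $\Psi$ of a tuple whose only non-trivial entries are $a$ and $b$, in positions $t$ and $t'$ say. So $b_k$ has entries $a$ and $b_{k'}$ in positions $t-k$ and $t'-k$ modulo $T$, where $k'$ increases by $1$ when $k$ increases by $T$. If $k\not\equiv l\pmod T$, this shows that $b_k$ and $b_l$ are distinct and commute. By induction on $|k-l|$ the same holds for all $k\ne l$. The $b_k$ therefore generate an infinite cyclic module over $\FF_2[\varphi^{\pm1}]$, which must be free. Thus $\langle b,\varphi\rangle$ is the lamplighter group, which has exponential growth.
\end{remark}

\end{document}
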